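# A counterexample to Zeeman's tolerance stability conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zeeman's conjecture, formulated by Takens in 1971, asserts that the orbits of a generic diffeomorphism, viewed as subsets of the manifold, change little under perturbation. We disprove it on every closed manifold of dimension at least three and in every $C^r$ topology, $1\le r\le\infty$. Tolerance stability fails throughout a $C^1$-open, $C^0$-dense set, which contains Axiom A diffeomorphisms without cycles. On a $C^1$-open and dense set of volume-preserving diffeomorphisms in these dimensions, tolerance stability is equivalent to being Anosov.

## 1. Introduction

Let $M$ be a closed connected smooth manifold of dimension $d$. Two diffeomorphisms are *orbitally $\varepsilon$-equivalent* if every full orbit of either one is at Hausdorff distance less than $\varepsilon$ from some full orbit of the other. Let $\mathcal D$ be a space of diffeomorphisms. A map $f\in\mathcal D$ is *tolerance stable in $\mathcal D$* if, for every $\varepsilon>0$, all maps in some neighbourhood of $f$ in $\mathcal D$ are orbitally $\varepsilon$-equivalent to $f$.

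This property is much weaker than structural stability, since it involves no conjugacy and ignores the order of the points on an orbit. It was proposed as a replacement after structural stability had been shown not to be dense.

**Zeeman's tolerance stability conjecture** [T1]. *The tolerance stable diffeomorphisms contain a residual subset of $\mathrm{Diff}^r(M)$.*

### Previous results

- Takens [T1, T2] proved that two one-sided versions, max- and min-tolerance stability, are generic. He also showed that the conjecture would follow if, generically, Hausdorff limits of pseudo-orbits were approximated by true orbits.
- White [W] disproved the more general formulation in which $\mathcal D$ is an arbitrary set of homeomorphisms.
- The conjecture holds for homeomorphisms in the $C^0$ topology. This is due to Odani [Od] for $d\le3$ and to Mazur [M] in general. See [K, §4] for a summary of the results of Takens, White and Mazur.
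- Crovisier [C1] proved that, $C^1$-generically, *finite* pseudo-orbits are Hausdorff approximated by *finite* orbit segments. He records the conjecture for $\mathrm{Diff}^1(M)$ as open in [C2, §4.4].
- Osipov [Os] found an open subset of $\mathrm{Diff}^1(S^2\times S^1)$ on which the orbital shadowing property fails. This obstructs Takens's sufficient condition. It does not decide the conjecture, because a pseudo-orbit need not be an orbit of a $C^r$-close diffeomorphism.

To my knowledge, the conjecture has remained open for every $r\ge1$ and $d\geq 2$.

### New results

**Theorem A.** *Let $d\ge3$. There is a $C^1$-open set $\mathcal U\subset\mathrm{Diff}^1(M)$ with the following properties.*

1. *For every $1\le r\le\infty$, no $f\in\mathcal U\cap\mathrm{Diff}^r(M)$ is tolerance stable in $\mathrm{Diff}^r(M)$.*
2. *$\mathcal U$ contains $C^\infty$ Axiom A diffeomorphisms without cycles.*
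3. *$\mathcal U$ is $C^0$-dense in $\mathrm{Diff}^1(M)$.*

*In particular, tolerance stability is not dense in $\mathrm{Diff}^r(M)$, and the conjecture is false.*

Recall that $f$ has a *robust heterodimensional cycle* if it has transitive hyperbolic sets $\Lambda_0,\Gamma_0$ of different unstable dimensions whose continuations satisfy
$$W^u(\Lambda_0)\cap W^s(\Gamma_0)\neq\emptyset,\qquad W^u(\Gamma_0)\cap W^s(\Lambda_0)\ne\emptyset$$
for all diffeomorphisms $C^1$-close to $f$.

**Theorem B.** *The set $\mathcal U$ contains a $C^1$-open and dense subset of the diffeomorphisms with a robust heterodimensional cycle. Consequently, if a $C^1$-generic diffeomorphism is tolerance stable, then any two periodic orbits in the same chain recurrence class have the same unstable dimension. If it also has finitely many chain recurrence classes, it is Axiom A.*

**Theorem C.** *Let $d\ge3$ and fix a smooth volume form. There is an open and dense subset of $\mathrm{Diff}^1_{\rm vol}(M)$ such that, for every $1\le r\le\infty$, a $C^r$ element of this subset is tolerance stable in $\mathrm{Diff}^r_{\rm vol}(M)$ if and only if it is Anosov.*

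For example, on $S^3$ the tolerance stable volume-preserving diffeomorphisms are $C^1$-nowhere dense.

The following simpler result shows that the dimension bound is sharp in the Axiom A class.

**Proposition D.** *If $d\le2$ and $1\le r\le\infty$, then tolerance stability is $C^r$-generic among Axiom A diffeomorphisms without cycles.*

We do not decide the conjecture for all surface diffeomorphisms. By Proposition D, its failure on a surface in the $C^1$ topology would disprove Smale's conjecture on the $C^1$-density of hyperbolicity.

### Method

The key idea is Osipov's Main Lemma [Os, Lemma 1]. If a set approaches a saddle only along its stable manifold, then every orbit Hausdorff close to that set lies on the stable manifold. Hausdorff closeness can therefore force a heteroclinic connection. Missing connections between saddles of different indices had earlier been used against ordinary shadowing [BDT].

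We add a way to produce such sets from *true orbits of $C^\infty$-small perturbations*, at a scale $\varepsilon$ that does not shrink with the perturbation. No connecting lemma is needed for this step. The examples use an affine blender in the sense of Bonatti and Díaz [BD1].

## 2. Notation and standard facts

We write $N_\varepsilon(A)$ for the open $\varepsilon$-neighbourhood of $A$ and $d_H$ for Hausdorff distance. A *$\delta$-chain* is a finite $\delta$-pseudo-orbit. Hyperbolic sets are compact and invariant. Those denoted $\Lambda$ or $\Gamma$ have constant unstable dimension, written $u(\cdot)$. Put
$$W^s_\eta(b)=\{z:\operatorname{dist}(f^kz,f^kb)\le\eta\ \text{ for all }k\ge0\}.$$

We use the following facts [KH, §§6.4, 18.1, 18.2]. A hyperbolic set $\Gamma$ of a $C^1$ diffeomorphism $f$ has a compact neighbourhood whose maximal invariant set $\widehat\Gamma$ is hyperbolic. There is $\eta_0>0$ such that:

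**(H1)** For each $0<\eta\le\eta_0$ there is $\delta>0$ such that every bi-infinite $\delta$-pseudo-orbit in $N_\delta(\Gamma)$ is $\eta$-shadowed by an orbit in $\widehat\Gamma$. Two orbits in $\widehat\Gamma$ that are $\eta_0$-close at all times coincide.

**(H2)** For $b\in\widehat\Gamma$, the set $W^s_{\eta_0}(b)$ lies in a $C^1$ disc $W^s_{\rm loc}(b)$. These discs depend continuously on $b$, and the diameters of their forward iterates tend to zero uniformly. The analogous statement holds for unstable discs.

**(H3)** Every $g$ that is $C^1$-close to $f$ has a hyperbolic continuation $\Gamma_g$, conjugate to $\Gamma$ by a unique homeomorphism close to the inclusion. The conjugacy and the local stable and unstable discs depend continuously on $g$. If $\Gamma$ is the maximal invariant set of a compact neighbourhood, then so is $\Gamma_g$.

We also use that Axiom A without cycles is equivalent to hyperbolicity of the chain recurrent set, and is a $C^1$-open condition.

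## 3. An obstruction to tolerance stability

Let $\Gamma$ be a hyperbolic set and $Q\subset\Gamma$ a periodic orbit. We say that a point $x$ can be *steered to $Q$ in $\Gamma$* if $\omega(x)\subset\Gamma$ and one of the following holds:

- $\omega(x)=Q$;
- $\omega(x)\cap Q=\emptyset$, and some $c\in\omega(x)$ is joined to $Q$ by a $\delta$-chain in $\Gamma$ for every $\delta>0$.

**Definition.** A *rising connection* of $f$ consists of hyperbolic sets $\Lambda,\Gamma$ with $u(\Lambda)<u(\Gamma)$, periodic orbits $P\subset\Lambda$ and $Q\subset\Gamma$, and a point $x$ that can be steered to $Q$ in $\Gamma$ under $f$, and to $P$ in $\Lambda$ under $f^{-1}$.

**Theorem 1.** *Suppose that $f\in\mathrm{Diff}^1(M)$ has a rising connection. Then there are $\varepsilon>0$ and smooth diffeomorphisms $\phi_n,\phi_n'\to\mathrm{id}$ in the $C^\infty$ topology such that, for every $n$, the maps $\phi_n\circ f$ and $\phi_n'\circ f$ are not orbitally $\varepsilon$-equivalent. The maps $\phi_n,\phi'_n$ can be chosen to preserve any given smooth volume form.*

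By the triangle inequality, such an $f$ is not tolerance stable in any space $\mathrm{Diff}^r(M)$ or $\mathrm{Diff}^r_{\rm vol}(M)$ that contains it.

The point of the next lemma is that a single neighbourhood $V^+$ works for the whole sequence.

**Lemma 2.** *Suppose that $x$ can be steered to $Q$ in $\Gamma$. Put $A^+=\Gamma\cup\{f^kx:k\ge1\}$. For every $\sigma>0$ there are points $x_n^+\in W^s(Q)$ with $x_n^+\to x$ such that*
$$K^+=\overline{\{f^kx_n^+:n\ge1,\ k\ge1\}}$$
*has the following properties:*

*(a) $K^+\subset N_\sigma(A^+)$;*

*(b) there is a compact neighbourhood $V^+$ of $Q$ with*
$$f(K^+\cap V^+)\subset\operatorname{int}V^+,\qquad \bigcap_{k\ge0}f^{-k}(V^+)\subset W^s(Q).$$

*Proof.* Let $\operatorname{dist}'$ be the distance of a Riemannian metric adapted to $Q$. Choose a small compact local stable manifold $W$ of $Q$ and $\theta<1$ such that $f(W)\subset W$ and
$$\operatorname{dist}'(fz,Q)\le\theta\operatorname{dist}'(z,Q)\qquad(z\in W).$$
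We construct the sequence so that (a) holds and
$$K^+\subset C\cup f^{-l}(W) \tag{1}$$
for some integer $l\ge 0$ and some compact set $C$ disjoint from $Q$.

This implies (b). Indeed, $f^{-l}(W)$ is a finite union of compact embedded discs in which $W$ is a neighbourhood of $Q$. So the closure of $f^{-l}(W)\setminus W$ misses $Q$. For small $\rho$, the set $V^+=\{\operatorname{dist}'(\cdot,Q)\le\rho\}$ therefore satisfies $K^+\cap V^+\subset W$. This gives the first inclusion in (b). The second is the stable manifold theorem.

If $\omega(x)=Q$, take $x_n^+=x$. Otherwise choose $\eta>0$ with
$$5\eta<\min\{\sigma,\ \eta_0,\ \operatorname{dist}(\omega(x),Q)\},$$
and let $\delta<\eta$ be given by (H1). Fix, once and for all, a $\delta$-chain $c=c_0,\dots,c_\ell$ in $\Gamma$ with $c_\ell\in Q$.

For large $m$, the forward orbit of $y=f^mx$ stays arbitrarily close to $\omega(x)$. Precede it by the backward orbit of a nearby point of $\omega(x)$, and apply (H1) with accuracy $\delta/2$. This gives $m$ and $b\in\widehat\Gamma$ such that $y\in W^s_\eta(b)$ and the whole orbit of $b$ lies in $N_\delta(\omega(x))$. By (H2), $\omega(b)=\omega(x)$.

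Choose $k_n\to\infty$ with $\operatorname{dist}(f^{k_n}b,c)<\delta$. The sequence
$$\dots,\ f^{-1}b,\ b,\ \dots,\ f^{k_n-1}b,\ c_0,\dots,c_\ell,\ fc_\ell,\ f^2c_\ell,\dots \tag{2}$$
is a $\delta$-pseudo-orbit in $N_\delta(\Gamma)$, with $b$ at time $0$. Let $b_n\in\widehat\Gamma$ be a point that $\eta$-shadows it. Every limit point of $(b_n)$ $\eta$-shadows the full orbit of $b$, so $b_n\to b$.

By (H2) there are $y_n\in W^s_{\rm loc}(b_n)$ with $y_n\to y$. For large $n$ we have $y_n\in W^s_{2\eta}(b_n)$. To see this, note that uniform contraction of the discs handles all times beyond some fixed time, and convergence handles the finitely many earlier times.

Thus the forward orbit of $y_n$ $3\eta$-shadows (2). In particular, it lies in $N_{4\eta}(\Gamma)$, and
$$f^ky_n\in N_{4\eta}(\omega(x))\quad(0\le k<k_n),\qquad f^{k_n+\ell}y_n\in W^s_{3\eta}(c_\ell).$$
The chain $c_0,\dots,c_\ell$ does not depend on $n$. Hence there is an $l$, independent of $n$, with $f^ky_n\in f^{-l}(W)$ for all $k\ge k_n$.

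Put $x_n^+=f^{-m}y_n$. For $1\le k<m$ we have $f^kx_n^+\to f^kx\notin Q$. After discarding finitely many $n$, we obtain (a) and (1). Here $C$ is the union of $\overline{N_{4\eta}(\omega(x))}$ and small closed balls around $fx,\dots,f^{m-1}x$. ∎

*Proof of Theorem 1.* The sets $\Lambda$ and $\Gamma$ are disjoint, since their unstable dimensions differ. Since $\alpha(x)\subset\Lambda$ and $\omega(x)\subset\Gamma$, the sets
$$A^-=\Lambda\cup\{f^{-k}x:k\ge1\},\qquad\{x\},\qquad A^+=\Gamma\cup\{f^kx:k\ge1\}$$
are compact and pairwise disjoint. Choose $\sigma$ so that their $2\sigma$-neighbourhoods are pairwise disjoint.

Lemma 2 gives $x_n^+,K^+,V^+$. Applied to $f^{-1},\Lambda,P$, it gives $x_n^-\in W^u(P)$, $K^-$ and $V^-$. Note that $f^{\pm1}x\in K^\pm$ and $f^{\pm1}(K^\pm)\subset K^\pm$.

**Step 1: the perturbations.** Let $B\subset N_\sigma(x)$ be an open coordinate ball centred at $x$. Choose a smooth family of diffeomorphisms $\varphi_v$, for small $v\in\mathbb R^d$, supported in $B$, such that $\varphi_0=\mathrm{id}$ and $\varphi_v(z)=z+v$ on a smaller ball $B'$ around $x$.

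This family can be taken volume preserving. Use a chart in which the volume is Lebesgue. Cutting off a primitive of $\iota_{e_i}\mathrm{vol}$ gives a compactly supported divergence-free field $X_i$ equal to $e_i$ near $x$. Let $\varphi_v$ be the time-one map of $\sum v_iX_i$.

Put $f_v=\varphi_v\circ f$ and $v_n=x_n^+-x_n^-$, so that $v_n\to0$. The sets $K^\pm$ miss $B$. Hence, for large $n$,
$$Z_n=\{f^{-k}x_n^-:k\ge1\}\cup\{f^kx_n^+:k\ge0\}$$
is an orbit of $f_{v_n}$. It lies in $K^-\cup\{x_n^+\}\cup K^+$, and its closure contains $P\cup Q$.

**Step 2: the scale.** By compactness and Lemma 2(b), we can choose $\varepsilon\in(0,\sigma)$ such that
$$N_{3\varepsilon}(x)\subset B',\qquad N_\varepsilon(Q)\subset V^+,\qquad N_\varepsilon(P)\subset V^-,$$
and, for both signs,
$$f^{\pm1}\big(N_{3\varepsilon}(x)\cup N_\varepsilon(K^\pm)\big)\subset N_\sigma(K^\pm),\tag{3}$$
$$f^{\pm1}\big(N_\varepsilon(K^\pm)\cap V^\pm\big)\subset V^\pm.\tag{4}$$
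From now on, $n$ is so large that $\operatorname{dist}(x_n^+,x)<\varepsilon$, and $v$ is so small that $\varphi_v$ moves every point by less than $\varepsilon$.

**Step 3: Hausdorff closeness forces a connection.** Using the invariant manifolds of the unperturbed map $f$, define
$$E=\{z^+-z^-:\ z^+\in W^s(Q)\cap B,\ z^-\in W^u(P)\cap B\}\subset\mathbb R^d .$$
We claim that if $f_v$ has an orbit $Z$ with $d_H(Z,Z_n)<\varepsilon$, then $v\in E$.

Such an orbit satisfies
$$Z\subset N_\varepsilon(K^-)\cup N_{2\varepsilon}(x)\cup N_\varepsilon(K^+).\tag{5}$$
It meets $N_\varepsilon(P)$ and $N_\varepsilon(Q)$, and it contains a point $z^+\in N_{2\varepsilon}(x)$. The point $z^-=\varphi_v^{-1}(z^+)$ lies in $N_{3\varepsilon}(x)\subset B'$, so $z^+-z^-=v$.

Suppose that $w=z^+$ or $w\in Z\cap N_\varepsilon(K^+)$. By (3), $fw\in N_{2\sigma}(A^+)$. This set misses $B$ and $N_\varepsilon(K^-)$. So $f_vw=fw$, and by (5) this point lies in $N_\varepsilon(K^+)$. The same reasoning applies backwards, starting from $f_v^{-1}z^+=f^{-1}z^-$. By induction, for all $k\ge1$,
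$$f_v^kz^+=f^kz^+\in N_\varepsilon(K^+),\qquad f_v^{-k}z^+=f^{-k}z^-\in N_\varepsilon(K^-).$$

A point of $Z\cap N_\varepsilon(Q)$ must therefore be $f^kz^+$ for some $k\ge1$. It lies in $V^+$, and by (4) so do all its forward iterates. Hence $z^+\in W^s(Q)$. In the same way $z^-\in W^u(P)$. This proves the claim.

**Step 4: conclusion.** The set $E$ is a $C^1$ image of a second countable manifold of dimension
$$(d-u(\Gamma))+u(\Lambda)<d.$$
It therefore has Lebesgue measure zero. Choose $v_n'\to0$ outside $E$. For large $n$, no orbit of $f_{v_n'}$ is at Hausdorff distance less than $\varepsilon$ from the orbit $Z_n$ of $f_{v_n}$. Take $\phi_n=\varphi_{v_n}$ and $\phi'_n=\varphi_{v_n'}$. ∎

## 4. Proof of Theorem A

**Let $\mathcal U$ be the $C^1$-interior of the set of diffeomorphisms that have a rising connection.** Part 1 of Theorem A follows from Theorem 1. We now construct elements of $\mathcal U$.

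### 4.1 A local model

Write points of $\mathbb R^d$ as $(z,t)$, where $z=(s,y)\in\mathbb R\times\mathbb R^{d-2}$. Let $Y$ be the closed unit ball of $\mathbb R^{d-2}$ and $e_1$ its first basis vector. Put
$$R=[-1,1]\times Y,\qquad R_j=\left[\tfrac j2-\tfrac1{10},\ \tfrac j2+\tfrac1{10}\right]\times Y\qquad(j=-1,0,1).$$

Take Smale's standard three-legged horseshoe $h$. This is an orientation-preserving, S-shaped embedding of a smooth compact convex neighbourhood $D$ of $R$ into its interior, with the following properties.

- Near pairwise disjoint, slightly enlarged compact product neighbourhoods $R_j'\subset\operatorname{int}D$ of the $R_j$,
$$h(s,y)=\Big((-1)^j\,10\,(s-\tfrac j2),\ \tfrac1{10}J_jy+\tfrac j2e_1\Big),\qquad J_j=\operatorname{diag}((-1)^j,1,\dots,1).$$
- The chain recurrent set consists of the horseshoe $\Sigma=\bigcap_kh^k(R_{-1}\cup R_0\cup R_1)$ and a finite set $S$ of hyperbolic attracting periodic points outside $R$.
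- The point $z_*=(0,e_1/4)$, which lies between two legs, is not in $h(D)$.

By the disc theorem, there is an isotopy $(\psi_a)_{0\le a\le1}$ of $\mathbb R^{d-1}$, supported in $\operatorname{int}D$, with $\psi_0=\mathrm{id}$ and $h(z)=\psi_1(z/2)$ on $D$. Use this formula to extend $h$ to $\mathbb R^{d-1}$. Then $h^{-1}(z)=2z$ for $z\notin D$.

Choose a smooth function $\tau:\mathbb R^{d-1}\to[-\frac12,\frac12]$ that equals $-j/2$ near $R_j'$ and vanishes near $S$ and outside $D$. Choose a smooth compactly supported function $\chi:\mathbb R\to[0,1]$ with $\chi=1$ on $[-5,5]$ and $|\chi'|\le1$. Define
$$F(z,t)=\big(\psi_{\chi(\tilde t)}(z/2),\ \tilde t\big),\qquad \tilde t=\tfrac54t+\chi(t)\tau(z).$$
Since $\partial\tilde t/\partial t\ge\frac34$, the map $(z,t)\mapsto(z,\tilde t)$ is a diffeomorphism, and hence so is $F$. Outside a compact set, $F$ equals the linear saddle $L(z,t)=(z/2,\frac54t)$. For $|t|\le3$,
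$$F(z,t)=\big(h(z),\ \tfrac54t+\tau(z)\big).\tag{6}$$
Also $|\tilde t|-2\ge\frac54(|t|-2)$, so every compact invariant set lies in $\{|t|\le2\}$.

Put
$$N=(R_{-1}'\cup R_0'\cup R_1')\times[-3,3],\qquad N^*=(R_{-1}'\cup R_1')\times[-3,3].$$
The maximal invariant set $\Gamma$ of $N$ is the graph over $\Sigma$ of the function
$$t(z)=-\sum_{k\ge0}(4/5)^{k+1}\tau(h^kz).$$
It lies in $\operatorname{int}N$ and is conjugate to the full shift on three symbols. On $N$, the derivative of $F$ is diagonal, expands $s$ and $t$, and contracts $y$. So $\Gamma$ is a transitive hyperbolic set with $u(\Gamma)=2$.

The origin is a fixed point $Q\in\Gamma$. The maximal invariant set $\Gamma^*$ of $N^*$ is contained in $\Gamma\cap\operatorname{int}N^*$ and misses $Q$.

A *horizontal arc* is a $C^1$ graph $\{(s,y(s),t(s)):|s|\le1\}$ such that
$$|y|<1,\qquad |t(0)|<1,\qquad |y'|<\tfrac1{100},\qquad |t'|<\tfrac1{100}.$$
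The next lemma is the usual blender argument.

**Lemma 3.** *If $g$ is sufficiently $C^1$-close to $F$ near $N$, then every horizontal arc contains a point $x$ with $\omega_g(x)\subset\Gamma_g^*$.*

*Proof.* Let $\gamma$ be a horizontal arc. Take $j=1$ if $t(0)\ge0$, and $j=-1$ otherwise. Along $\gamma$ we have $-0.01<jt<1.01$, so $|\frac54t-\frac j2|<0.77$.

By (6), the image under $F$ of the part of $\gamma$ over $R_j'$ is a graph over a fixed interval containing $[-1,1]$ in its interior. On this graph $|y|\le0.6$ and $|t|\le0.77$, and both slopes are at most $1/800$. These margins are independent of $\gamma$. So, for all $g$ close to $F$ and all horizontal arcs $\gamma$, the set $g(\gamma\cap N^*)$ contains a horizontal arc.

Starting from $\gamma_0=\gamma$, choose horizontal arcs $\gamma_{k+1}\subset g(\gamma_k\cap N^*)$. The nonempty compact sets $g^{-k}(\gamma_k)$ are nested. A point $x$ in their intersection has its forward orbit in $N^*$. By (H3), $\omega_g(x)\subset\Gamma_g^*$. ∎

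We will also need the orbit of $w=(z_*,0)$. The point $z_-=h^{-1}(z_*)$ lies outside $D$, so $h^{-k}(z_-)=2^kz_-$ for $k\ge0$. Also $h^k(z_*)=10^{-k}z_*\in R_0$ for $k\ge 0$. Thus $\tau$ vanishes on the whole orbit of $z_*$, and
$$F^k(w)\to Q,\qquad F^{-k-1}(w)=(2^kz_-,0)\quad(k\ge0).\tag{7}$$

### 4.2 Inserting the model into $M$

Choose a Morse function on $M$ with a critical point $O$ of index one. Choose a descending gradient-like flow with hyperbolic zeros whose time-one map is $L$ in a chart centred at $O$.

In a flow box around an orbit converging to $O$, insert the standard cancelling pair of critical points of indices zero and one, with that orbit as its axis. One unstable separatrix of the new saddle $P$ ends at the new sink. The other continues along the chosen orbit to $O$.

Let $f_0$ be the time-one map of the resulting flow. Its chain recurrent set consists of finitely many hyperbolic fixed points, and $u(P)=1$. Near $O$, the manifold $W^u(P)$ contains a ray in $\{t=0\}$. Rotations of the $z$-coordinates commute with $L$, so we may assume that this ray has direction $(z_-,0)$.

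For small $\kappa>0$, replace $L$ in the chart by $\kappa F(\cdot/\kappa)$. This defines a smooth diffeomorphism $f_1$ of $M$ that differs from $f_0$ only in a ball of radius $O(\kappa)$. Rescale the chart so that $f_1$ is given there by $F$. By (7), for small $\kappa$,
$$w\in W^u(P)\cap W^s(Q)\quad\text{for }f_1.$$

**Lemma 4.** *For small $\kappa$, the map $f_1$ is Axiom A without cycles.*

*Proof.* As $\kappa\to0$, we have $f_1\to f_0$ uniformly. The chain recurrent set is upper semicontinuous in the $C^0$ topology. So the chain recurrent set of $f_1$ lies in any prescribed small balls around the fixed points of $f_0$. Take these balls so small that the image of one meets no other, and that each contains no full $f_0$-orbit except its centre. Away from $O$, only the hyperbolic fixed points of $f_0$ are then chain recurrent for $f_1$.

Let $X$ be the part of the chain recurrent set in the ball around $O$. It is compact and $F$-invariant, so it lies in $\{|t|\le2\}$. A homeomorphism of a compact space is chain recurrent when restricted to its chain recurrent set, so $F|_X$ is chain recurrent. By (6), $X$ projects into $\Sigma\cup S$. Hence $X\subset\Gamma\cup(S\times\{0\})$, and both of these sets are hyperbolic. ∎

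### 4.3 Making the connection robust

Take a small ball around $w$ that misses $F(N)$ and the rest of the closure of the orbit of $w$. This is possible because $z_*\notin h(D)$.

Let $f_2=\varphi\circ f_1$, where $\varphi$ is a smooth diffeomorphism close to the identity, supported in this ball and fixing $w$. Then $f_2=F$ near $N$, the orbit of $w$ is unchanged, and $f_2$ is still Axiom A without cycles. The germ of $W^u(P)$ at $w$ is replaced by its image under $\varphi$. Choose $\varphi$ so that the tangent to this germ has nonzero $s$-component.

Thus $W^u(P)$ contains a small graph $s\mapsto(y(s),t(s))$ with $y(0)=e_1/4$ and $t(0)=0$. On $R_0'\times[-3,3]$, the map is
$$(s,y,t)\mapsto(10s,\ y/10,\ 5t/4).$$
For large $k$, the $k$-th iterate of the small graph therefore contains the graph of
$$s\mapsto\big(10^{-k}y(10^{-k}s),\ (5/4)^k\,t(10^{-k}s)\big)$$
over a neighbourhood of $[-1,1]$. These functions tend to zero in $C^1$. So $W^u(P)$ contains a horizontal arc, and the same holds for $W^u(P_g)$ whenever $g$ is $C^1$-close to $f_2$.

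For every such $g$, Lemma 3 gives a point $x$ with
$$\alpha_g(x)=P_g,\qquad\omega_g(x)\subset\Gamma_g^*\subset\Gamma_g\setminus Q_g.$$
Since $\Gamma_g$ is transitive, $x$ can be steered to $Q_g$ in $\Gamma_g$. Taking $\Lambda=P_g$, we obtain a rising connection, because $u(P_g)=1<2=u(\Gamma_g)$. Hence $f_2\in\mathcal U$. This proves part 2, and with part 1 it disproves the conjecture.

### 4.4 Density in the $C^0$ topology

Carry out the construction on the sphere $S^d$. The argument of §4.3 uses only the dynamics near $N$ and near a compact piece of $W^u(P)$. We may therefore modify $f_2$ near one of its sources so that it becomes the identity near that point. Removing the point gives a compactly supported diffeomorphism $G$ of $\mathbb R^d$. Every diffeomorphism $C^1$-close to $G$ on a large ball has a rising connection in that ball.

Now let $f\in\mathrm{Diff}^1(M)$. After an arbitrarily $C^0$-small perturbation, obtained by smoothing and closing a recurrent orbit, $f$ is smooth and has a periodic point. By a further modification in an arbitrarily small neighbourhood of this point, its return map becomes locally either the identity or a reflection. In the second case, take a ball off the mirror and double the period. In both cases there are $p\geq 1$ and an arbitrarily small closed ball $B$ such that
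$$B,\ fB,\ \dots,\ f^{p-1}B\ \text{ are disjoint},\qquad f^p|_B=\mathrm{id}.$$

Let $G_B$ be a copy of $G$ supported in $\operatorname{int}B$, and put $g=G_B\circ f$. Then $g$ is $C^0$-close to $f$, and $g^p|_B=G_B$. For every $g'$ that is $C^1$-close to $g$, the map $(g')^p$ has a rising connection in $B$. Replace each of its hyperbolic sets and periodic orbits by the union of its $p$ disjoint iterates under $g'$. This gives a rising connection of $g'$. So $g\in\mathcal U$, which proves part 3. ∎

## 5. Proofs of Theorems B and C

We use three published results.

**(G1)** (Bonatti–Crovisier [BC].) For generic $f$ in $\mathrm{Diff}^1(M)$ or in $\mathrm{Diff}^1_{\rm vol}(M)$, the chain recurrence class of each hyperbolic periodic orbit equals its homoclinic class. In the volume-preserving case this class is $M$.

**(G2)** (Bonatti–Díaz [BD2].) A generic $f\in\mathrm{Diff}^1(M)$ has a robust heterodimensional cycle if some chain recurrence class contains saddles of different unstable dimensions. A generic $f$ with finitely many chain recurrence classes either is Axiom A or has a robust heterodimensional cycle.

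**(G3)** (Crovisier [C2], stated in §0.3.a.) If $d\ge3$, every element of $\mathrm{Diff}^1_{\rm vol}(M)$ is approximated in that space by diffeomorphisms that are Anosov or have a robust heterodimensional cycle.

**Lemma 5.** *Let $\mathcal D$ be $\mathrm{Diff}^1(M)$ or $\mathrm{Diff}^1_{\rm vol}(M)$. Let $\mathcal R\subset\mathcal D$ be the open set of maps with a heterodimensional cycle that is robust in $\mathcal D$. Then an open and dense subset of $\mathcal R$ consists of maps with a rising connection.*

*Proof.* Let $f\in\mathcal R$ satisfy the conclusion of (G1). It suffices to show that every $g\in\mathcal D$ close to $f$ has a rising connection.

Let $\Lambda_0,\Gamma_0$ form the robust cycle, with $u(\Lambda_0)<u(\Gamma_0)$. They lie in a single chain recurrence class $C$.

By the Anosov closing lemma, there is a periodic orbit $Q_0\subset\widehat\Gamma_0$ in an arbitrarily small neighbourhood of $\Gamma_0$. The local stable and unstable discs of a point of $Q_0$ then meet transversally the local unstable and stable discs of a nearby point of $\Gamma_0$. So $Q_0\subset C$.

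By (G1), the periodic orbits homoclinically related to $Q_0$ are dense in $C$. The relatively open set $C\setminus\Gamma_0$ contains $\Lambda_0$, so it is nonempty. Hence one of these periodic orbits, say $Q$, is disjoint from $\Gamma_0$.

Let $\Gamma$ be the union of $\Gamma_0$, $Q_0$, $Q$, an orbit of transverse intersection from $\Gamma_0$ to $Q_0$, and one from $Q_0$ to $Q$. By transversality, $\Gamma$ is a hyperbolic set with $u(\Gamma)=u(\Gamma_0)$. Since $\Gamma_0$ is transitive, each of its points is joined to $Q$ by arbitrarily fine chains in $\Gamma$. The same construction for $f^{-1}$ gives a hyperbolic set $\Lambda\supset\Lambda_0$ and a periodic orbit $P\subset\Lambda\setminus\Lambda_0$.

By (H3), these disjointness and chain properties persist for $g$ close to $f$. Robustness of the cycle gives a point $x$ with $\alpha_g(x)\subset\Lambda_{0,g}$ and $\omega_g(x)\subset\Gamma_{0,g}$. Then $(\Lambda_g,\Gamma_g,P_g,Q_g,x)$ is a rising connection. ∎

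*Proof of Theorem B.* The first assertion is Lemma 5. It shows that $\mathcal R\setminus\mathcal U$ is nowhere dense. By Theorem 1, a generic diffeomorphism that is tolerance stable therefore has no robust heterodimensional cycle. Now apply (G2). ∎

*Proof of Theorem C.* Take the union of the Anosov diffeomorphisms and the open set given by Lemma 5. By (G3), this union is open and dense in $\mathrm{Diff}^1_{\rm vol}(M)$. Anosov diffeomorphisms are tolerance stable by (H3). The remaining elements are not, by the volume-preserving case of Theorem 1. ∎

## 6. Proof of Proposition D

Let $d\le2$, and let $\mathcal S\subset\mathrm{Diff}^r(M)$ be the open set of Axiom A diffeomorphisms without cycles. The space $\mathcal K$ of nonempty compact subsets of $M$ is compact for $d_H$. Fix a countable base $(\mathcal O_i)$ of its topology, and put
$$\mathcal E_i=\{g\in\mathcal S:\text{ the closure of some $g$-orbit belongs to }\mathcal O_i\}.$$

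We claim that $\mathcal E_i\subset\overline{\operatorname{int}\mathcal E_i}$. Let $g\in\mathcal E_i$, and let $x$ be a point whose orbit closure belongs to $\mathcal O_i$. If $x\in\Omega(g)$, then $g\in\operatorname{int}\mathcal E_i$ by (H3).

Otherwise $x\in W^u(a)\cap W^s(b)$ for some $a,b\in\Omega(g)$. Both manifolds have positive dimension, because $x\ne a,b$. Their dimensions therefore add up to at least $d$. Compose $g$ with a $C^r$-small perturbation of the identity that fixes $x$ and is supported away from $\Omega(g)$ and from the rest of the orbit of $x$. In this way we can make the intersection at $x$ transverse without changing the orbit of $x$. Call the resulting map $g_1$.

By (H3), the transverse intersection has a continuation $x'$ for every $g'$ close to $g_1$. Uniform contraction on stable and unstable discs, in forward and backward time respectively, gives
$$\sup_{k\in\mathbb Z}\operatorname{dist}\big((g')^kx',\,g_1^kx\big)\to0\qquad\text{as }g'\to g_1.$$
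So $g_1\in\operatorname{int}\mathcal E_i$, which proves the claim.

By the claim, the boundary of each $\mathcal E_i$ in $\mathcal S$ is nowhere dense. Let $f\in\mathcal S$ lie outside all these boundaries, which is a generic condition. Given $\varepsilon>0$, cover $\mathcal K$ by finitely many sets $\mathcal O_i$ of diameter less than $\varepsilon$. For $g$ close to $f$ and each of these indices $i$, we have $g\in\mathcal E_i$ if and only if $f\in\mathcal E_i$. Thus $f$ and $g$ are orbitally $\varepsilon$-equivalent. ∎
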